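# Exact slowdown and Stokes–Einstein breakdown in kinetically constrained lattice gases in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the high-density dynamics of the one- and two-vacancy assisted triangular lattice gases, with complete proofs. Let $c$ be the vacancy concentration. In the strong glassformer, the self-diffusion constant is asymptotic to $Ac^2$ with $A$ in closed form, and the structural relaxation time is asymptotic to $c^{-2}\ln(1/c)/(\pi\sqrt3)$. We obtain its self-intermediate scattering function at all wavevectors and times. In the fragile glassformer, the relaxation time and the inverse diffusion constant both equal $\exp[(\pi^2+o(1))/c]$. Neither model therefore has a fractional Stokes–Einstein exponent in the limit $c\to0$. In the strong model the violation is exactly logarithmic.

## I. Introduction

As a liquid approaches its glass transition, structural relaxation slows down faster than self-diffusion does. Kinetically constrained lattice gases reproduce this decoupling without any static correlations. Pan, Garrahan and Chandler [1] measured it in two models of Jäckle and Krönig [2], the (1)-TLG and the (2)-TLG. For the first they fitted $\tau_\alpha\sim c^{-2.29}$ and $D_s\sim\tau_\alpha^{-0.88}$, noting that logarithmic corrections were an alternative reading. For the second they fitted $\ln\tau_\alpha\propto c^{-1.76}$ and $D_s\sim\tau_\alpha^{-0.58}$. They also collapsed the wavevector-dependent relaxation times onto an empirical master curve.

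Fitted exponents of this kind have since been revised for facilitated spin models [3–5], and a sharp constant is known for the two-spin facilitated model [6]. Published estimates for lattice gases are coarser. They give $D_s$ of order $c^2$ for the triangular Kob–Andersen model [7], and $D_s>0$ for noncooperative models in general [8]. For the cooperative Kob–Andersen model on the square lattice [9,10], they place $\ln(1/D_s)$ between constant multiples of $1/c$ and $\ln^2(1/c)/c$ [11]. The wavevector dependence has been treated by continuous-time random walk approximations [12] and, for unconstrained gases, by assuming independent vacancies [13]. Our aim is to replace the fits of Ref. [1] by exact asymptotic laws for the interacting systems.

Section II defines the models and states the results. Sections III and IV prove them for the strong and the fragile model. Section V treats persistence times, and Section VI the Stokes–Einstein relation and the associated lengthscale. Section VII lists what remains open.

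## II. Models and variational details

Particles occupy the infinite triangular lattice, with unit vectors $e_k=(\cos k\pi/3,\sin k\pi/3)$. A particle jumps at rate one to an empty neighboring site, subject to a constraint on the two sites adjacent to both ends of the jump. At least one of them must be empty in the (1)-TLG, and both in the (2)-TLG. Times are six times longer if measured in sweeps of one attempted direction per particle. In equilibrium, sites are empty independently with probability $c$.

Let $X_t$ be the position of a tagged particle. Brackets denote the equilibrium average with the particle initially at the origin, and $\|\cdot\|$ is the corresponding $L^2$ norm. We set
$$D_s=\lim_{t\to\infty}\frac{\langle|X_t|^2\rangle}{4t},\qquad F_s(\mathbf q,t)=\langle e^{i\mathbf q\cdot X_t}\rangle .$$
Here $\mathbf q\ne0$ lies in the first Brillouin zone and $q=|\mathbf q|$. The time at which $F_s$ reaches $1/e$ is $\tau(\mathbf q)$, and $\tau_\alpha$ is its value at any fixed $\mathbf q$. All limits are $c\to0$. Constants $C$ may depend on fixed auxiliary parameters such as $\epsilon$.

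**Theorem 1.** *In the (1)-TLG,*
$$D_s=(A+o(1))c^2,\qquad A=\frac32\,\frac{5\pi-6\sqrt3}{\pi+6\sqrt3}=0.589\ldots,$$
*and*
$$\sup_{\mathbf q,t}\left|F_s(\mathbf q,t)-e^{-t/\tau_1(q)}\right|\to0,\qquad 
\tau_1(q)=\frac1{c^2}\left[\frac1{Aq^2}+\frac{\ln(1/c)}{\pi\sqrt3}\right].$$

**Theorem 2.** *In the (2)-TLG, $c\ln(1/D_s)\to\pi^2$, and $c\ln[q^2\tau(\mathbf q)]\to\pi^2$ uniformly in $\mathbf q$.*

We use test functions $F=u\cdot X+f$ and $F=e^{i\mathbf q\cdot X}f$, where $u$ is a unit vector and $f$ depends on the configuration seen from the tagged particle. If $\nabla F$ is the change of $F$ in a jump, the energy of $F$ is
$$\mathcal E(F)=\tfrac12\Big\langle\sum_{\text{allowed jumps}}|\nabla F|^2\Big\rangle .$$
The variational formula for reversible lattice gases [14,10] reads
$$D_s=\inf_{f\ \text{local}}\mathcal E(u\cdot X+f).\tag{1}$$

By reversibility, $F_s=\langle e^{-t\mathcal H}1\rangle$, where $\mathcal H\ge0$ is the self-adjoint operator with quadratic form $\mathcal E(e^{i\mathbf q\cdot X}f)$. Hence $F_s$ decreases in $t$. Also $|e^{-t\mathcal H}1|\le1$ pointwise. Jensen's inequality for the spectral measure of $f/\|f\|$ gives
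$$F_s(\mathbf q,t)\ge\exp\!\left[-t\,\mathcal E(e^{i\mathbf q\cdot X}f)/\|f\|^2\right]-4\|f-1\|.\tag{2}$$

## III. Dynamical slowdown in the (1)-TLG

### A. Reduction to a resistor network

Consider first a lattice that is full except for two vacancies on a bond $b$. Its states are the pairs $(X,b)$, and a jump moves $b$ to another side of an elementary triangle. For a function $\phi$ of these states put
$$E(\phi)=\tfrac12\sum_b\ \sum_{\text{jumps from }(0,b)}|\nabla\phi|^2 .$$

Given $F$, let $\phi(X,b)$ be its average conditional on the position $X$ and on $b$ being empty. Then
$$\mathcal E(F)\ge\frac{c^2}{1+c}\,E(\phi).\tag{3}$$
To see this, take a jump of the pair from $b=\{a,y\}$ to $\{a,x\}$. Exchanging the contents of $x$ and $y$ maps the first conditional measure to the second. When $b$ is empty, this exchange is either an allowed jump or the identity. Let $1_b$ indicate that $b$ is empty, and let $k$ count the empty common neighbors of $x$ and $y$. By Cauchy–Schwarz,
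$$c^4|\nabla\phi|^2=|\langle1_b\nabla F\rangle|^2\le\langle1_bk\rangle\langle1_b|\nabla F|^2/k\rangle\le c^2(1+c)\langle1_b|\nabla F|^2/k\rangle .$$
On summing over $a,x,y$, each allowed jump occurs $k$ times. This proves (3).

With the tagged particle initially at the origin, each triangle $T$ carries three mutually accessible states. If the origin is a corner of $T$, these are the states with the tagged particle on one corner and the other two corners empty. Let $V(T)$ be the mean of $\phi$ over the three states.

Let $T_0,\dots,T_5$ be the triangles around the origin. Their centers $\mathbf m_k$ have length $1/\sqrt3$. Since $T_k$ and $T_{k+2}$ are translates, the two kinds of test function give
$$V(T_k)=u\cdot\mathbf m_k+v_\pm\qquad\text{or}\qquad V(T_k)=e^{i\mathbf q\cdot\mathbf m_k}v_\pm ,\tag{4}$$
where the constant $v_\pm$ depends only on the parity of $k$.

For three numbers, $\sum_{j<k}|\phi_j-\phi_k|^2=3\sum_j|\phi_j-\text{mean}|^2$. Each state $(0,b)$ belongs to the two triangles bordering $b$. Therefore
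$$E(\phi)\ge W(V):=\tfrac32\sum_{b\not\ni0}|\nabla_bV|^2,\tag{5}$$
where $\nabla_bV$ is the difference of $V$ across $b$. Conversely, given $V$ of the form (4), define $\phi(0,b)$ as the average of $V$ on the two sides of $b$. Then $E(\phi)\le W(V)$. The problem has become one about a honeycomb network with the six edges of its central hexagon removed.

### B. The self-diffusion constant

In the intact honeycomb network of unit resistors, the resistances between nodes one, two and three steps apart around a hexagon are $2/3$, $1$ and $2\sqrt3/\pi$. These follow by the star–triangle transformation and harmonicity from the values $1/3$ and $2\sqrt3/\pi-2/3$ for first and second neighbors on the triangular lattice [15].

Inject a current $u\cdot\mathbf m_k$ at each $T_k$. The resulting potential at $T_k$ is $\beta\,u\cdot\mathbf m_k$, where
$$\beta=-\tfrac12\left(\tfrac23-1-\tfrac{2\sqrt3}{\pi}\right)=\tfrac16+\tfrac{\sqrt3}{\pi}.$$
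Let $U$ be this potential divided by $\beta$. It is a dipole field, so $U=O(1/r)$ and $\nabla U=O(1/r^2)$ at distance $r$.

For $U$, the two hexagon edges at $T_k$ together carry away the current $u\cdot\mathbf m_k$. The outer edge carries the remainder, $(\beta^{-1}-1)u\cdot\mathbf m_k$. Since $\tfrac32(\beta^{-1}-1)=A$, summation by parts gives, for bounded $V$,
$$W(U,V):=\tfrac32\sum_{b\not\ni0}\nabla_bU\,\nabla_bV=A\sum_k(u\cdot\mathbf m_k)V(T_k).\tag{6}$$
Over either parity of $k$, $\sum\mathbf m_k=0$ and $\sum(u\cdot\mathbf m_k)^2=1/2$. Thus $W(U)=A$, and $W(U,V)=A$ for every $V$ of the first form in (4). Cauchy–Schwarz gives $W(V)\ge A$. By (1), (3) and (5),
$$D_s\ge Ac^2/(1+c).$$

For the opposite bound, cut $U$ off linearly at a large fixed radius $r_0$, so that its energy is at most $A+\epsilon$. Form the corresponding finitely supported $\phi$, and put $\chi=\sum_b\phi(0,b)1_b$. The function $u\cdot X+\chi$ changes only in jumps within distance $r_0+3$ of the tagged particle. If the disc of radius $r_0+10$ contains exactly two vacancies, these are the single-pair jumps. More vacancies occur with probability $O(c^3)$. Hence
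$$\mathcal E(u\cdot X+\chi)\le(A+\epsilon)c^2+O(c^3),\tag{7}$$
uniformly in $u$. This proves the first part of Theorem 1.

### C. The self-intermediate scattering function

*Lower bound.* Let $d$ be the distance from the tagged particle to the nearest midpoint of an empty bond. Put $r_1=r_0+10$ and $R=1/[c\ln(1/c)]$. For $a\in[0,1]$, let $\psi(r)$ equal $a$ below $r_1$, equal $1$ above $R$, and be linear in $\ln r$ in between.

Suppose a jump takes a pair from $b$ to $b'$. If no third vacancy is nearby, $\psi(d)$ changes by at most $|\psi(|b|)-\psi(|b'|)|$, where $|b|$ is the distance of the midpoint of $b$. Otherwise it changes by at most the oscillation of $\psi$ on $[|b|-3,|b|+3]$, and these configurations have probability $O(c^3)$. To leading order each triangle contributes $\frac38c^2\psi'^2$, and there are $4/\sqrt3$ triangles per unit area. So
$$\mathcal E(\psi(d))\le(1+o(1))\frac{\sqrt3c^2}{2}\int\psi'^2\,2\pi r\,dr=(1+o(1))\frac{\pi\sqrt3\,c^2(1-a)^2}{\ln(1/c)}.\tag{8}$$

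Take $u=\mathbf q/q$ and $f=\psi(d)e^{iq\chi}$. Whenever a jump changes $u\cdot X+\chi$, we have $\psi(d)=a$ both before and after it. Therefore
$$\mathcal E(e^{i\mathbf q\cdot X}f)\le a^2q^2\,\mathcal E(u\cdot X+\chi)+\mathcal E(\psi(d)).$$
By (7) and (8), the best choice of $a$ makes this at most $(1+C\epsilon)/\tau_1(q)$. Moreover $\|f-1\|^2=O(c^2R^2)\to0$. As $\epsilon$ is arbitrary, (2) gives, uniformly in $\mathbf q$ and $s$,
$$F_s(\mathbf q,s\tau_1)\ge e^{-s}-o(1).\tag{9}$$

*Upper bound.* We claim that, uniformly in $\mathbf q$ and in $|f|\le1$,
$$|\langle f\rangle|\le\left[(1+o(1))\,\tau_1(q)\,\mathcal E(e^{i\mathbf q\cdot X}f)\right]^{1/2}+o(1).\tag{10}$$

Let $V$ be the network function associated with $e^{i\mathbf q\cdot X}f$, so $|V|\le1$. Send across each bond, away from the origin, a current equal to the angle that the bond subtends at the origin, divided by $2\pi$. Each $T_k$ emits $1/6$, and the current is conserved at all other triangles.

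Now take $R=\ln(1/c)/c$, and multiply the current by a cutoff that falls linearly from $1$ at distance $R$ to $0$ at $2R$. Call the result $J$. There are $2/\sqrt3$ sites per unit area, and the squared sines of the three bond directions sum to $3/2$. Thus
$$\tfrac23\sum_bJ_b^2=\frac{\ln R}{\pi\sqrt3}+O(1).\tag{11}$$
Summation by parts gives
$$\sum_bJ_b\nabla_bV=\sum_Tw(T)V(T)-\tfrac16\sum_kV(T_k).$$
The weights $w(T)=O(R^{-2})$ sum to one and are supported on $O(R^2)$ distant triangles.

The first term on the right equals $\langle fY\rangle$, where $Y=(3c^2)^{-1}\sum_Tw(T)\sum_{b\subset T}1_b$. This variable has mean one and variance $O((cR)^{-2})\to0$. Hence
$$\langle f\rangle=\sum_bJ_b\nabla_bV+\tfrac16\sum_kV(T_k)+o(1).\tag{12}$$
By passing to subsequences, it suffices to consider two cases.

Suppose $q$ stays away from zero. The nodes $T_k$ and $T_{k+2}$ are joined by a short path in the network. By (4), $|1-e^{i\mathbf q\cdot e_j}||v_\pm|\le CW^{1/2}$ for every $j$. So the second term in (12) is $O(W^{1/2})$.

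Suppose instead that $q\to0$. Expanding (4) and (6) with $u=\mathbf q/q$ gives
$$\tfrac16\sum_kV(T_k)=\frac{v_++v_-}2+O(q)=\frac{W(U,V)}{iAq}+O(q).$$
Then (12) holds with the second term removed and $J$ replaced by $J-3i\nabla U/(2Aq)$. The added current is purely imaginary, so it raises (11) by exactly $W(U)/(Aq)^2=1/(Aq^2)$.

In both cases Cauchy–Schwarz yields $|\langle f\rangle|\le[(1+o(1))c^2\tau_1W]^{1/2}+o(1)$. With (3) and (5), this proves (10).

Finally take $f=(1+\tau_1\mathcal H)^{-1}1$. Then $|f|\le1$, and
$$\mu:=\langle f\rangle=\int_0^\infty e^{-s}F_s(\mathbf q,s\tau_1)\,ds,\qquad \tau_1\mathcal E=\mu-\|f\|^2\le\mu-\mu^2 .$$
Equation (10) gives $\mu^2\le\mu-\mu^2+o(1)$, so $\mu\le\frac12+o(1)$. Together with (9), this forces $F_s(\mathbf q,s\tau_1)\to e^{-s}$ in $L^1(e^{-s}ds)$. Monotonicity in $s$ makes the convergence uniform. Theorem 1 follows. ∎

## IV. Dynamical slowdown in the (2)-TLG

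Motion in the (2)-TLG requires large hexagonal structures of vacancies, whose growth was already considered in Ref. [2]. We show that all such structures are rare, and then construct one of nearly optimal probability that moves cheaply. Put
$$\gamma=-\ln(1-c),\qquad g(s)=-\ln(1-e^{-s}),\qquad G(m)=\int_0^mg(s)\,ds .$$
The function $g$ is convex and decreasing, and $6G(\infty)=\pi^2$.

### A. Probability of a large hexagon

For $x=x_1e_0+x_2e_1$, define $n_0=x_1$, $n_1=x_1+x_2$, $n_2=x_2$ and $n_{i+3}=-n_i$. A *hexagon* is a finite nonempty set of sites $H=\{n_i\le h_i,\ i=0,\dots,5\}$, possibly degenerate, with $h_i=\max_Hn_i$. Its sides have lengths $a_i=h_{i-1}+h_{i+1}-h_i$, and its perimeter is $P=\sum h_i$.

Two hexagons *touch* if they contain equal or adjacent sites. To *merge* them is to replace them by the smallest hexagon containing both, whose perimeter is at most $P_1+P_2+2$. A hexagon is *spanned* if it can be built by merges from distinct single vacancies. Write $p(H)$ for the probability of this event.

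By induction on the merges, every lattice line meeting a spanned hexagon contains one of its vacancies. In some direction there are at least $P/3+1$ such lines, each with at most $P/2+1$ sites in $H$. Hence
$$p(H)\le\exp\left[-(P/3+1)\,g(\gamma(P/2+1))\right].\tag{13}$$

**Lemma 1.** *For every $\epsilon>0$ there is $K$ such that, for small $c$, $p(H)\le e^{-(\pi^2-\epsilon)/c}$ whenever $K\le\gamma P\le3K$.*

The proof follows Holroyd's decomposition [16] (see also [17]). An explicit potential replaces the variational problem over growth histories.

*The potential.* Put $y_i=\gamma h_i$, $\alpha_i=\gamma a_i$ and $m=\gamma P/6$, so that $0\le\alpha_i\le3m$. Define
$$\delta=3m^2-\tfrac12\sum_i\alpha_iy_i,\qquad \Phi=6G(m)-g'(m)\,\delta .$$
The circulant map $y\mapsto\alpha$ has eigenvalue $1$ on constant vectors and no other positive eigenvalue, so $\delta\ge0$. Also $\delta\le3m^2$, because $\sum\alpha_iy_i$ is proportional to the area.

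Regard the $y_i$ as real variables in the convex cone $\alpha_i\ge0$. Since $\partial\delta/\partial y_i=m-\alpha_i$ and $g''\ge0$,
$$\partial\Phi/\partial y_i\le g(m)+g'(m)(\alpha_i-m)\le g(\alpha_i).\tag{14}$$
The function $-sg'(s)=s/(e^s-1)$ is decreasing and at most one. Its average over $[0,m]$ is $G(m)/m-g(m)$. The first inequality in (14) therefore also gives
$$\partial\Phi/\partial y_i\le g(m)-mg'(m)\le G(m)/m\le\Phi/(6m).\tag{15}$$

Fix a large $B$, and set $\Psi=\min(\Phi,6Bm)$ and $g_B=\min(g,B)$. By (15), the ratio $\Psi/(6m)$ does not increase when a hexagon is enlarged; we assign it the value $B$ on single sites. If $H$ is the merge of $H_1$ and $H_2$, it follows that
$$\Psi(H)\le\Psi(H_1)+\Psi(H_2)+2\gamma B.\tag{16}$$
Where $\Psi=6Bm$, we have $B\le\Phi/(6m)\le g(m)+3/2$. There $g(\alpha_i)\ge g(3m)\ge g(m)-\ln3\ge B-3$. Combining this with (14) and (15), on both branches of the minimum,
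$$(1-3/B)\,\partial\Psi/\partial y_i\le g_B(\alpha_i).\tag{17}$$

*One growth step.* Let $H\subset H'$, with $\gamma P'\le3K$. Put $d_i=h_i'-h_i$, and suppose $\gamma\sum d_i\le\kappa$. Let $D(H,H')$ be the event that each line $n_i=j$ with $h_i<j\le h_i'$ contains a vacancy in $H'$. It depends only on sites outside $H$.

At most $(\sum d_i)^2/2$ sites lie on more than one of these lines, and a vacancy at such a site serves at most three lines. The remaining parts of the lines are disjoint, and those of family $i$ have at most $a_i$ sites. Given $k$ vacancies on the shared sites, the probability of $D$ is thus at most $\exp[3Bk-\sum d_ig_B(\alpha_i)]$. Averaging over $k$,
$$-\ln\operatorname{Prob}(D)\ge\sum_id_i\left[g_B(\alpha_i)-\kappa e^{3B}\right].$$
The function $g_B$ has Lipschitz constant at most $e^B$, and $g_B(\alpha_i)\ge g_B(2K)>0$. Integrate (17) along the segment from $H$ to $H'$. For $\kappa$ small in terms of $B$ and $K$, the result is
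$$\operatorname{Prob}(D)\le\exp\left[-\theta\,(\Psi(H')-\Psi(H))/\gamma\right],\qquad\theta=1-4/B.\tag{18}$$

*Induction.* We claim that $p(H)\le c^{-C_j}e^{-\theta\Psi(H)/\gamma}$ whenever $\gamma P\le\min(j\kappa,3K)$. For $j=1$ and small $\kappa$, (13) gives $p(H)\le e^{-BP}$, which suffices.

Now let $H'$ be spanned, with $\gamma P'>\kappa$. In its tree of merges, choose a node $H$ with $\gamma(P'-P)\le\kappa$ neither of whose children has this property. The children $H_1,H_2$ are spanned by disjoint sets of vacancies, and $D(H,H')$ occurs. The van den Berg–Kesten inequality [18] and independence give
$$p(H')\le\sum_{H_1,H_2}p(H_1)\,p(H_2)\operatorname{Prob}(D(H,H')).$$
There are at most $c^{-C}$ terms, and both children are covered by the previous value of $j$. Equations (16) and (18) complete the induction.

Only $\lceil3K/\kappa\rceil$ steps are needed. For $\gamma P\ge K$ we have $\Psi\ge\min(6G(K/6),BK)$. Taking $B$ and $K$ large proves Lemma 1. ∎

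### B. Caging

Merging vacancies until no two hexagons touch produces their *closure*. Any family of mutually non-touching hexagons that covers the vacancies contains each spanned hexagon within one member. So the closure is the minimal such family.

An allowed jump leaves the closure unchanged. Indeed, the three vacancies it uses are connected, and the smallest hexagon containing them also contains the jumping particle. The same is true of the reverse jump.

Put $L=K/\gamma$. Let $H_*$ be the union of the spanned hexagons of perimeter less than $L$ that contain the tagged particle. Let $X+\boldsymbol\chi$ be the center of mass of $H_*$, with $\boldsymbol\chi=0$ if $H_*$ is empty. Then $|\boldsymbol\chi|\le L$, and only jumps within distance $L$ can affect $H_*$.

Consider the hexagonal window of side $\lceil2L\rceil$ about the particle. Suppose it contains no spanned hexagon with perimeter in $[L,3L]$. Then all hexagons in the closure of its vacancies have perimeter below $L$, since the first merge to reach $L$ cannot exceed $3L$. In that case $H_*$ is the member of this closure containing the particle, if there is one, and no jump changes $H_*$ or $X+\boldsymbol\chi$. Lemma 1 and a union bound now give, for small $c$,
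$$\mathcal E(u\cdot(X+\boldsymbol\chi))\le e^{-(\pi^2-2\epsilon)/c}.\tag{19}$$

The probability that $H_*$ is nonempty tends to zero. To see this, note that at most $(P+1)^6$ hexagons of perimeter $P$ contain the origin. For $P<L$, the bound (13) is at most $(1-e^{-K})^{P/3}$, and it vanishes as $c\to0$ for each fixed $P$. Dominated convergence applies.

Using (1), and (2) with $f=e^{i\mathbf q\cdot\boldsymbol\chi}$, we obtain the lower bounds on $1/D_s$ and $q^2\tau(\mathbf q)$ in Theorem 2.

### C. A mobile droplet

The converse uses nested droplets, an idea due to Hartarsky, Martinelli and Toninelli for a nonconservative model [6]. Here vacancies cannot be created and the tagged particle must be followed. We therefore work with fixed permutations of sites, in the spirit of the multistep moves of Refs. [8,11].

Consider the arrangements $\omega$ of a fixed collection of particles, at most one of them tagged, in a finite region $\Lambda$. A permutation $\sigma$ of sites has *cost $\mathcal K$ on an event $\mathcal A$* if, for all $F$,
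$$\sum_{\omega\in\mathcal A}|F(\sigma\omega)-F(\omega)|^2\le\mathcal K^2\sum_\omega\sum_{\text{jumps}}|\nabla F|^2 .\tag{20}$$
Only jumps whose four sites lie in $\Lambda$ are counted. By the triangle inequality, costs add under composition of permutations and under union of events. The inverse $\sigma^{-1}$ has the same cost on $\sigma\mathcal A$. All arrangements have equal equilibrium weight, so (20) can be averaged over equilibrium.

The *row* along a side of a hexagon consists of the outside sites adjacent to two sites of that side. Its *slot* is the row without its two end sites. A row is *open* if it contains a vacancy. For a unit vector $e$, the set $(Z+e)\setminus Z$ consists of two *leading* rows of $Z$ and a corner site. Likewise $Z\setminus(Z+e)$ consists of two *trailing* rows of $Z+e$ and a corner site.

Fix a small $\epsilon$ and a scale $M\ge c^{-3}$. Put $s_0=\lceil\ln^2M\rceil$ and $s_{j+1}=s_j+\lfloor\epsilon s_j\rfloor$, stopping at the first $s_j\ge M$. Let $Z_0$ be a regular hexagon of side $s_0$. To pass from side $s_j$ to side $s_{j+1}$, make three extensions
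$$Z_n=Z_{n-1}+\{0,u,\dots,wu\},\qquad w=s_{j+1}-s_j,$$
with $u=e_0,e_2,e_4$ in turn. There are $N=O(\ln M)$ levels $n$. The *inner rows* of level $n$ are the $2w$ leading rows, for direction $u$, of the hexagons $Z_{n-1}+ku$ with $0\le k<w$.

The *parking sites* are the points of a sublattice of spacing $10$ that lie in $Z_0$, at distance at least $10$ from its boundary. Assign three of them to each level, and call these its *pockets*. Define events as follows.

- $\mathcal C_0$: all of $Z_0$ is empty, except possibly the pockets.
- $\mathcal C_n$: the event $\mathcal C_{n-1}$ holds, the pockets of level $n$ are empty, and each inner slot of level $n$ contains a vacancy.

The slots are disjoint. Stage $j$ has $6(s_{j+1}-s_j)$ of them, each with at least $s_j-2$ sites. Comparison with $\int_0^\infty g(cs/(1+2\epsilon))\,ds$ gives
$$\varrho:=\operatorname{Prob}(\mathcal C_N)\ge\exp\left[-(1+2\epsilon)\pi^2/c-C\ln^5M\right].\tag{21}$$
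The last term accounts for emptying $Z_0$.

**Lemma 2.** *For $0\le n\le N$, the following operations have cost at most $\mathcal K_n=e^{Cs_0^2}M^{Cn}$.*

*(S) A shift in a direction $e\in\{e_0,e_2,e_4\}$, on the event that $\mathcal C_n$ holds and both leading rows are open. This is a fixed permutation, performed within $Z_n\cup(Z_n+e)$. It translates $Z_0$ and all inner slots of levels at most $n$ by $e$, and translates each leading row onto the parallel trailing row.*

*(E) The exchange of a pocket of level greater than $n$ with a site in a row of $Z_n$, on the event that $\mathcal C_n$ holds and this row is open before and after. It is performed within $Z_n$ and this row.*

Inverting (S) gives shifts in the other three directions.

*Level zero.* In an open row, a particle next to a vacancy has three consecutive empty neighbors, so it can step into $Z_0$. It can then travel to any free parking site, passing around the occupied ones. An open row can thus be emptied one particle at a time. Once both leading rows are empty, a particle on the corner site can enter too.

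There are of order $s_0^2$ parking sites and only $O(s_0+N)$ particles. Parked particles can therefore be rearranged arbitrarily, and each can be moved by one step. Applying this to the initial and final arrangements of (S) or (E) connects them by allowed jumps. There are at most $e^{Cs_0^2}$ arrangements, so choosing a self-avoiding path for each gives the stated cost.

*Permuting two rows.* Assume the lemma at level $n-1$, and write $Z=Z_{n-1}$. By rotation, take $u=e_0$, pointing to the right. Call the level-$n$ pockets $p_1,p_2,p_3$. We first prove an auxiliary statement.

> (P) Choose at most two rows, each an inner row of level $n$ or a row of $Z_n$. Let $\pi$ permute their sites and the pockets of level at least $n$ other than $p_1,p_2$. Then $\pi$ has cost $M^C\mathcal K_{n-1}$, within $Z_n$ and the chosen rows, on the following event: $\mathcal C_{n-1}$ holds, $p_1$ and $p_2$ are empty, and the chosen rows and all inner rows of level $n$ are open before and after $\pi$.

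Each site $x$ of a chosen row lies in a row of some $Z+ku$, $0\le k\le w$, and outside the region swept in reaching that position. To exchange $x$ with a pocket, shift $Z$ through $k$ steps, apply (E), and invert the shifts. The net effect is just the exchange. It requires only that the inner rows crossed be open, and that this row of $Z+ku$ be open before and after. Call this an *elementary exchange*.

Fix a *guard site* in each chosen row. For the top or bottom row of $Z_n$, choose a site common to the corresponding rows of all the $Z+ku$. One exists because $w$ is less than the side of $Z$.

Let $\Gamma$ exchange the guard sites with $p_1$ and $p_2$. It consists of elementary exchanges; for a top or bottom row, we split the event according to a value of $k$ whose row is open. Afterwards the guard sites are empty.

The permutation $\Gamma\pi\Gamma$ fixes the guard sites. It is a product of $O(M)$ exchanges between a pocket and a non-guard site. Each is elementary, because the guards keep the rows open. A final $\Gamma$ is the inverse of placing guards in the arrangement $\pi\omega$, which also satisfies the hypotheses. Since $\pi=\Gamma(\Gamma\pi\Gamma)\Gamma$, this proves (P).

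Statement (E) at level $n$ is a special case of (P).

*Shift along $u$.* Let $R_k^+$ and $R_k^-$ be the upper-right and lower-right rows of $Z+ku$. Use (P) to exchange $R_w^\pm$ with $R_{w-1}^\pm$ by translation, then $R_{w-1}^\pm$ with $R_{w-2}^\pm$, and so on. This advances every inner row by $u$ and brings the contents of the leading rows to $R_0^\pm$. Now apply (S) to $Z$.

*Sideways shift.* Take $e=e_2$; the case $e_4$ is its mirror image. The leading rows of $Z_n$ are its top and upper-left rows.

The top row of $Z_n$ consists of the top row of $Z$ and further sites $t_0,\dots,t_{w-1}$. The bottom row of $Z_n+e$ consists of the bottom row of $Z+e$ and further sites $b_0,\dots,b_{w-1}$.

For $k<w$, the row $R_k^++e$ is $R_k^+$ slid one site along its own line, and its upper end is $t_k$. Since $e_0+e_2=e_1$, the row $R_{k+1}^-+e$ is $R_k^-$ slid one site along its own line. Each old inner slot therefore lies in one of these new rows. Proceed as follows.

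1. Use (P) to exchange $p_3$ with a site $x$ in the top row of $Z$, which opens that row.
2. Apply (S) to $Z$ in direction $e$. This carries the upper-left row to $R_0^-+e$, and the vacancy at $x$ to a site $x'$ in the bottom row. It does not touch the level-$n$ slots or the $t_k$. All rows needed below are now open, so (P) applies to $Z_n+e$.
3. Slide each old slot by one site onto the slot of the new row containing it, leaving the $t_k$ fixed.
4. Exchange $R_0^-+e$ with $R_1^-+e$, then $R_1^-+e$ with $R_2^-+e$, and so on. The original upper-left row ends in the trailing row $R_w^-+e$. The old lower-right slots have now moved by $e_1-e_0=e$, as have the upper-right ones.
5. Exchange $t_k$ with $b_k$ for each $k$. The vacancies in the slots and at $x'$ keep the rows open.
6. Exchange the shifted pocket $p_3+e$ with $x'$. The bottom row now holds the original contents of the top row, so it is still open.

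The composition has all the properties listed in (S). It uses at most $M^C$ operations of level $n-1$. This proves Lemma 2. ∎

### D. Moving the tagged particle

Let $\Theta$ exchange the contents of the origin and a neighboring site $e$, carrying the tagged particle to $e$. We show that, for small $c$ and both kinds of test function,
$$\langle|F\circ\Theta-F|\rangle\le\left[T\,\mathcal E(F)\right]^{1/2},\qquad T=e^{(1+3\epsilon)\pi^2/c}.\tag{22}$$
By symmetry take $e=e_2$. Let $Z^*$ be a translate of $Z_N$ whose upper-right row contains $0$ and $e$. Put $R=\lceil M^2\varrho^{-1/2}\rceil$, and consider the starting positions $Z^*-z$, where $z=ie_0+je_1$ and $0\le i,j<R$.

Let $\mathcal G_M$ be the event that both of the following hold.

- The translate of $\mathcal C_N$ occurs at some starting position.
- Every lattice segment of $M$ sites within distance $CR$ of the origin contains a vacancy.

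At least $R^2/(CM^2)$ starting positions are mutually disjoint. Using (21) and $M\ge c^{-3}$,
$$\operatorname{Prob}(\mathcal G_M^c)\le e^{-M^2/C}+CR^2e^{-c(M-1)}\le e^{-\sqrt M}.\tag{23}$$

Partition $\mathcal G_M$ into events $\mathcal A_z$ according to the first suitable $z$. Shift the droplet from $Z^*-z$ to $Z^*$ by steps $e_0$ and $e_1$, along a staircase that follows the straight segment. Call the resulting permutation $\sigma_z$.

The leading rows at each step lie beyond the region already swept, so they are open. The row containing $0$ and $e$ is never touched. Hence $\Theta=\sigma_z^{-1}\Theta\sigma_z$, and the middle factor is an instance of (P).

For a step $s$, let $r_s$ be the number of steps remaining, including $s$. Let $\mathcal E_s$ be the part of $\mathcal E(F)$ due to jumps inside the two droplet positions involved. By (20) and Cauchy–Schwarz,
$$\|1_{\mathcal A_z}(F\circ\sigma_z-F)\|^2\le2\mathcal K_N^2\Big(\sum_s\mathcal E_s^{1/2}\Big)^2\le C\mathcal K_N^2\ln R\,\sum_sr_s\mathcal E_s .$$
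At most $CR^2/r_s$ staircases use a given step, and each jump enters at most $CM^2$ of the $\mathcal E_s$. The sum over $z$ is thus at most $C\mathcal K_N^2M^2R^2\ln R\;\mathcal E(F)$.

The return journey obeys the same bound. The middle factor contributes at most $C\mathcal K_N^2M^2\mathcal E(F)$ for each $z$, where $M^2$ counts the possible positions of the tagged particle. Altogether,
$$\|1_{\mathcal G_M}(F\circ\Theta-F)\|^2\le T_M\,\mathcal E(F),\qquad T_M=\exp\left[(1+2\epsilon)\pi^2/c+C\ln^5M\right].$$

Now take $M_k=2^k\lceil c^{-3}\rceil$. By (23), almost surely some $\mathcal G_{M_k}$ occurs. Splitting according to the first such $k$ and using Cauchy–Schwarz,
$$\langle|F\circ\Theta-F|\rangle\le\Big[T_{M_0}^{1/2}+\sum_{k\ge1}e^{-\sqrt{M_{k-1}}/2}\,T_{M_k}^{1/2}\Big]\mathcal E(F)^{1/2}.$$
This proves (22).

The map $\Theta$ preserves the equilibrium distribution seen from the tagged particle. For $F=e\cdot X+f$ we therefore have $\langle F\circ\Theta-F\rangle=1$. Equations (1) and (22) give $D_s\ge1/T$.

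For $F=e^{i\mathbf q\cdot X}f$ with $f=e^{-t\mathcal H}1$, the same average is $(e^{i\mathbf q\cdot e}-1)F_s(\mathbf q,t)$. The spectral theorem gives $\mathcal E(F)\le1/t$. Choosing the best of the six directions $e$,
$$F_s(\mathbf q,t)\le\frac Cq\sqrt{T/t}.\tag{24}$$
Thus $q^2\tau(\mathbf q)\le CT$. As $\epsilon$ is arbitrary, Theorem 2 follows. ∎

## V. The distribution of persistence times

Let $\mathcal P(t)$ be the probability that an initially occupied site has not changed by time $t$. It is at most the probability that $X_t=0$, which is the average of $F_s(\mathbf q,t)$ over the Brillouin zone.

A lower bound comes from the semigroup killed at the first jump of the tagged particle. For it, (2) holds with $\mathcal P(t)$ on the left and energy $\mathcal E(f)$, provided $f$ vanishes whenever that particle can jump.

In the (1)-TLG, take $f=\psi(d)$ with $a=0$. Equation (8) and Theorem 1 give
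$$\mathcal P(s\tau_\alpha)\to e^{-s}.$$
Persistence times are therefore asymptotically exponential.

In the (2)-TLG, let $f$ indicate that $H_*$ is empty. The argument for (19) also bounds $\mathcal E(f)$. Together with (24), this shows that $c$ times the logarithm of the persistence time tends to $\pi^2$ in probability.

## VI. The breakdown of the Stokes–Einstein relation and the Fickian lengthscale

In both models,
$$\xi=\lim_{c\to0}\frac{\ln(1/D_s)}{\ln\tau_\alpha}=1 .$$
The fractional exponents $0.88$ and $0.58$ thus describe a finite range of densities. Similarly, the exponents $2.29$ and $1.76$ in the relaxation times have the limiting values $2$ and $1$.

The Stokes–Einstein relation nevertheless fails in the (1)-TLG. With $\ell^*=\sqrt{D_s\tau_\alpha}$ as in Refs. [1,12], Theorem 1 gives
$$\ell^{*2}=D_s\tau_\alpha=\left(\frac{A}{\pi\sqrt3}+o(1)\right)\ln\frac1c,\qquad\frac{A}{\pi\sqrt3}=0.108\ldots$$
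It also determines the master curve, uniformly in $\mathbf q$:
$$\frac1{D_sq^2\tau(\mathbf q)}=\frac{1+o(1)}{1+q^2\ell^{*2}} .$$

The displacement distribution follows as well, since
$$F_s(\mathbf k/\ell^*,s\tau_\alpha)\to\exp\left[-\frac{sk^2}{1+k^2}\right].$$
Hence $X_{s\tau_\alpha}/\ell^*$ converges in law to a sum of independent jumps, whose number is Poisson with mean $s$. Each jump has density $K_0(r)/2\pi$, where $K_0$ is the modified Bessel function. This is the form found by Brummelhuis and Hilhorst for independent vacancies [13], and it is consistent with the random walk picture of Ref. [12].

In the (2)-TLG, Theorem 2 gives $\ell^*=e^{o(1/c)}$. This length therefore grows more slowly than any power of $\tau_\alpha$.

## VII. Discussion

The strong model is governed by the two-dimensional diffusion of vacancy pairs, which confirms the alternative reading mentioned in Ref. [1]. The leading law $c^{-2}\ln(1/c)$ has local exponent $2+1/\ln(1/c)$. At $c=0.03$ this is about $2.29$, corresponding to a Stokes–Einstein exponent near $0.88$. The agreement suggests the origin of the fitted values, although our theorems do not bound the corrections at that density.

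In the fragile model a single quantity, the probability $e^{-(\pi^2+o(1))/c}$ of a mobile droplet, controls diffusion, persistence and relaxation at every wavevector. We have not determined the subleading terms in this exponent. In particular, we do not decide whether $D_s\tau_\alpha$ diverges in the (2)-TLG. The four-point lengthscale measured in Ref. [1] also remains to be derived in both models.
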